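# The sharp cubic Weyl inequality and the second best Einstein metric in dimensions n ≥ 30

Claude

*Autonomous unpublished manuscript*

**Abstract.** Böhm and Wilking conjectured that for $n\ge12$ the Weyl operator of the Einstein product $S^{\lfloor n/2\rfloor}\times S^{\lceil n/2\rceil}$ maximizes $\langle W^2+W^\#,W\rangle$ among unit Weyl operators. We prove this for every $n\ge30$ and show that the maximizer is unique. It follows that this product is the second best Einstein metric in these dimensions, even in an $L^{n/2}$ sense. The proof combines the ordered-eigenvector method of Li and Petersen with a new fourth-moment inequality.

## 1. Introduction

For an algebraic curvature operator $R$ on $\mathbb R^n$, put $Q(R)=R^2+R^\#$ and $P(R)=\langle Q(R),R\rangle$. Norms are Hilbert–Schmidt norms on $\Lambda^2\mathbb R^n$. Let $W_{\rm sym}$ be the Weyl operator of the Einstein product $S^{\lfloor n/2\rfloor}\times S^{\lceil n/2\rceil}$, scaled to unit length. Then $P(W_{\rm sym})=\theta_n$, where

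$$
\theta_n^2=\frac{2(n-1)(n-2)}{n^2}\quad(n\text{ even}),\qquad
\theta_n^2=\frac{2(n-1)(n-3)}{(n+1)(n-2)}\quad(n\text{ odd}).
$$

**Conjecture** (Böhm–Wilking; see [Po, Conjecture A]). *For $n\ge12$, every Weyl operator satisfies $P(W)\le\theta_n\|W\|^3$.*

A related conjecture [Po, Conjecture B] says that for $n\ge7$ this product is the *second best Einstein metric*. That is, among positive Einstein metrics of nonconstant curvature, its curvature operator makes the smallest angle with the identity.

### Previous results

- The sharp constant for $n=4$ is $\sqrt{3/2}$.
- In higher dimensions, the published bounds I know of go back to Huisken [Hu] and are far from $\theta_n<\sqrt2$. For example, [C, Lemma 2.3] gives, in our normalization, the constant $2$ for $n=5$ and $5$ for $n\ge7$. Bounds of this kind underlie the pinching theorems in [HV, C, T, BCDM].
- In 2009 Wilking [Wi] announced that $\mathrm{scal}\ge\sqrt{2(n-1)(n-2)}\,\|W\|$ is Ricci flow invariant in large even dimensions. Invariance under Hamilton's ODE is equivalent to the conjectured inequality in those dimensions. The announcement gives no bound on the dimension, and I know of no published proof.
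- Poljsak [Po] assumes the conjecture, in its version for $n=10,11$, to obtain partial results on the second best metric.

### New results

**Theorem 1.** *Let $n\ge30$. Every Weyl operator on $\mathbb R^n$ satisfies*
$$P(W)\le\theta_n\|W\|^3 .$$
*Equality holds exactly for the nonnegative multiples of elements of the orbit $O(n)\cdot W_{\rm sym}$.*

Extension by zero to $\mathbb R^{30}$ gives $P(W)\le1.344\|W\|^3$ for $n<30$, which is within 10% of optimal. In particular, $\sqrt2$ is the best constant valid in all dimensions.

**Theorem 2.** *Let $(M^n,g)$ be closed and connected, with $n\ge30$ and $\mathrm{Ric}=\lambda g$, $\lambda>0$. Suppose that*
$$\Big(\frac1{\operatorname{vol}M}\int_M\|W\|^{n/2}\Big)^{2/n}\le\frac{\lambda}{\theta_n}.$$
*Then $g$ has constant curvature or is locally isometric to the Einstein product $S^{\lfloor n/2\rfloor}\times S^{\lceil n/2\rceil}$.*

The pointwise bound $\|W\|\le\lambda/\theta_n$ says exactly that the angle between the curvature operator and the identity is at most that of the product. So Theorem 2 proves the second conjecture for $n\ge30$, in a stronger form.

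**Theorem 3.** *Let $n\ge30$ and $c>0$. The cone $\{\mathrm{scal}\ge c\|W\|\}$ is invariant under Hamilton's ODE $R'=Q(R)$ if and only if*
$$n\theta_n\le c\le\frac{2(n-1)(n-2)}{n\theta_n}.$$
*For these $c$, the condition is preserved by the Ricci flow on closed manifolds.*

I do not settle either conjecture in dimensions below 30.

### Method

The key idea of Li and Petersen [LP1] is to estimate Lie brackets along the operator's own eigenvectors, in the order of the eigenvalues, and then to sum by parts. We apply this idea to the Euler–Lagrange equation $Q(W)=\theta W$ of a maximizer (Section 3).

Section 4 treats the action of $W$ on symmetric tensors. There, one large eigenvalue forces $W=W_{\rm sym}$. If there is no large eigenvalue, the two sections bound a fourth moment of the spectrum from above. Section 5 proves a contradictory lower bound.

## 2. Setup

Let $V=\mathbb R^n$, and identify $\Lambda^2V$ with $\mathfrak{so}(n)$ so that the $e_i\wedge e_j$, $i<j$, are orthonormal. Then $\|R\|^2=\frac14\sum R_{ijkl}^2$ and

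$$
Q(R)_{ijkl}=\sum_{p,q}\big(\tfrac12R_{ijpq}R_{klpq}+R_{ipkq}R_{jplq}-R_{iplq}R_{jpkq}\big).\tag{2.1}
$$

The gradient of $P$ is $3Q$, and $Q$ preserves Weyl operators [BW]. So a maximizer of $P$ among unit Weyl operators satisfies $Q(W)=\theta W$ with $\theta=P(W)$.

For $S^k\times S^l$ with Einstein constant $\lambda$, one has $Q(W)=\lambda W$ and $\|W\|^2=\frac{\lambda^2}2\big(\frac k{k-1}+\frac l{l-1}-\frac n{n-1}\big)$. This gives the stated value of $\theta_n$. For $n\ge30$ we have $\theta_n\ge\theta_{30}>1.3432$.

**Standing assumption for Sections 2–6:** $n\ge30$, and $W$ is a Weyl operator with

$$\|W\|=1,\qquad Q(W)=\theta W,\qquad\theta\ge\theta_n.$$

In particular $\theta>1.3432$ and $\theta^2>9/5$. Theorem 1 follows once we show that $W\in O(n)\cdot W_{\rm sym}$.

Give matrices the Frobenius norm, and define the self-adjoint operator
$$(\hat WB)_{ik}=\sum_{j,l}W_{ijkl}B_{jl}.$$
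On skew matrices it equals $W$, by the Bianchi identity. Let $\mu_1\ge\mu_2\ge\cdots$ be its eigenvalues there, with orthonormal eigenvectors $\omega_a$.

Let $A$ be the restriction of $\hat W$ to symmetric matrices, with eigenvalues $\nu_1\ge\nu_2\ge\cdots$ and orthonormal eigenvectors $h_a$. Then $A(\mathrm{id})=0$. Since $\operatorname{tr}\hat W^2=4$,
$$\sum\mu_a^2=1,\qquad\sum\nu_a^2=3.$$

Put $D^+=\sum\nu_a^2h_a\otimes h_a$, $D^-=\sum\mu_a^2\omega_a\otimes\omega_a$ and $D=D^++D^-$. Then

$$\sum_{p,q}W_{ipkq}W_{jplq}=D_{ik,jl},\qquad\sum_{p,q}W_{ijpq}W_{klpq}=4D^-_{ij,kl},\tag{2.2}$$

so that

$$Q(W)_{ijkl}=2D^-_{ij,kl}+D_{ik,jl}-D_{il,jk}.\tag{2.3}$$

Pairing with $W$ gives

$$\theta=\tfrac12\sum\nu_a^3+\tfrac32\sum\mu_a^3.\tag{2.4}$$

The fourth moment that we will estimate from both sides is
$$\mathfrak m=\tfrac12\sum\nu_a^4+\tfrac32\sum\mu_a^4 .$$

## 3. Ordered eigenvectors of W

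We use [LP1, Lemmas 3.2 and 3.3]. For a unit $L$ and an orthonormal family $X_1,\dots,X_k$ in $\mathfrak{so}(n)$,

$$|[L,X_1]|^2\le2,\qquad\sum_{s=1}^k|[L,X_s]|^2\le k+2.\tag{3.1}$$

We also use the scalar inequality established in the proof of [LP1, Lemma 3.2], which appears earlier in [GT]:

$$\sum_{i<j}\big((|x_i|+|x_j|)^2-1\big)_+\le1\qquad\text{whenever }\sum x_i^2=1.\tag{3.2}$$

Let $\eta_a$ be an orthonormal eigenbasis of $W$ in $\Lambda^2V$. Fix one member $\eta$, with eigenvalue $\mu$, and set $\kappa_{bc}=\langle[\eta,\eta_b],\eta_c\rangle^2$. This matrix is symmetric. Its diagonal vanishes, and so does the row belonging to $\eta$. The Lie-algebraic definition of $W^\#$ gives

$$\mu(\theta-\mu)=\langle W^\#\eta,\eta\rangle=\tfrac12\sum_{b,c}\kappa_{bc}\mu_b\mu_c.\tag{3.3}$$

For disjoint index sets $S,T$ we have

$$\sum_{b\in S,\,c\in T}\kappa_{bc}\le\min(|S|,|T|)+1.\tag{3.4}$$

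Indeed, the corresponding block $B$ of $\operatorname{ad}_\eta$ has rank $m\le\min(|S|,|T|)$. As in [LP1], apply (3.1) to the union of orthonormal bases of $(\ker B)^\perp$ and $\operatorname{im}B$. This gives $2\|B\|^2\le2m+2$.

**Lemma 4.** *All $\mu_a$ lie in $[-\frac1{2\theta},\frac1\theta]$. If $y_1\ge y_2\ge\cdots$ are the absolute values of $\mu_2,\mu_3,\dots$ in decreasing order, then*

$$\mu_1(\theta-\mu_1)\le2y_1y_2+\tfrac12\sum_{k\ge3}y_k^2.\tag{3.5}$$

*Proof.* First take $\mu=-\beta$, the lowest eigenvalue. Let $p_1\ge p_2\ge\cdots$ be the positive eigenvalues, and $q_1\ge q_2\ge\cdots$ the absolute values of the remaining negative ones. Pad both lists with zeros.

In (3.3), discard the pairs of equal sign. Then sum by parts in both indices, using (3.4):

$$
\beta(\theta+\beta)\le\sum_{i,j}(p_i-p_{i+1})(q_j-q_{j+1})\big(\min(i,j)+1\big)=p_1q_1+\sum_kp_kq_k.
$$

The right side is at most
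$$2p_1q_1+\tfrac12(1-\beta^2-p_1^2-q_1^2)\le\tfrac12(1-\beta^2)+\tfrac32q_1^2\le\tfrac12+\beta^2.$$
Hence $\theta\beta\le\frac12$.

Now take $\mu=\mu_1$, and index the other eigenvectors according to the $y_k$. The right side of (3.3) is at most $\frac12\sum\kappa_{bc}y_by_c$. Let $\tilde y$ be the sequence obtained by lowering $y_1$ to $y_2$. By (3.1), this lowers the sum by at most $2(y_1-y_2)y_2$. By (3.1) and summation by parts,
$$\tfrac12\sum\kappa_{bc}\tilde y_b\tilde y_c\le\tfrac12\sum_b|[\eta,\eta_b]|^2\,\tilde y_b^2\le y_2^2+\tfrac12\sum_b\tilde y_b^2 .$$
Adding the two bounds proves (3.5). The right side of (3.5) is at most $1-\mu_1^2$, so $\theta\mu_1\le1$. ∎

**Proposition 5.** $\sum\mu_a^4\le0.175\sum\mu_a^3+0.3268$.

*Proof.* Put
$$\psi(t)=t^2(t+0.373)(t-0.548)=t^4-0.175\,t^3-0.204404\,t^2.$$
It suffices to prove $\sum\psi(\mu_a)\le0.1223$. By Lemma 4, all $\mu_a$ lie in $[-0.373,0.745]$. So only eigenvalues above $0.548$ contribute positively. There are at most three of these, and $\psi$ is increasing above $0.548$.

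If $\mu_1\le0.66$, then $\mu_3\le1/\sqrt3$ shows that the sum is at most $2\psi(0.66)+\psi(0.58)<0.112$.

Suppose that $\mu_1>0.66$. Then $\mu_3<0.548$. If also $\mu_2\le0.548$, the sum is at most $\psi(0.745)<0.1223$.

In the remaining case $\mu_2>0.548$, so $y_1=\mu_2$. Put $z=\mu_1^2$ and $s=(1-z-\mu_2^2)^{1/2}$. By concavity, $t(\theta-t)\ge\frac49$ on $[0.66,1/\theta]$. Since $y_2\le s\le2\mu_2$, inequality (3.5) gives
$$\tfrac49\le2\mu_2y_2+\tfrac12(s^2-y_2^2)\le2\mu_2s .$$
Thus $\mu_2^2(1-z-\mu_2^2)\ge\frac4{81}$. As $z\ge\mu_2^2$, this implies first $\mu_2^2\le\frac49$ and then $\mu_2^2\le\frac89-z$. Therefore
$$\psi(\mu_2)\le\mu_2^4-0.3\mu_2^2\le(0.7-z)\mu_2^2-\tfrac4{81}\le(0.7-z)(\tfrac89-z)-\tfrac4{81}.$$
Adding $\psi(\sqrt z)$ gives a convex function of $z\in[0.66^2,0.745^2]$. Its values at both endpoints are less than $0.122$. ∎

## 4. Eigenvectors of A

### 4.1 An auxiliary bound

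Put $\nu_*=\frac n{n-1}\theta_n$, so that $1.34<\nu_*<\sqrt2$. For $x\in\mathbb R^n$ with $\sum x_i=0$ and $\sum x_i^2=1$, define
$$G_{ij}=x_ix_j+\frac{x_i^2+x_j^2}{n-2}-\frac1{(n-1)(n-2)}\quad(i\ne j),\qquad|G|^2=\sum_{i<j}G_{ij}^2 .$$
The row sums of $G$ vanish. So the $G_{ij}$ are the diagonal entries of the Weyl part of $h\wedge h$, where $h=\operatorname{diag}(x)$. For even $n$, the next bound is Huisken's [Hu].

**Lemma 6.** *We have $2|G|\le\nu_*$. Equality holds exactly when $x$ takes two values, with multiplicities $k=\lfloor n/2\rfloor$ and $l=\lceil n/2\rceil$.*

*Proof.* Using $|G|^2=\sum_{i<j}G_{ij}x_ix_j$, we find
$$4|G|^2=\frac{2(n-2)}{n-1}-\frac2{n-2}\Big(n\sum x_i^4-1\Big).$$
For even $n$, the claim is the Cauchy–Schwarz inequality $n\sum x_i^4\ge1$.

For odd $n$, put $\alpha=\sqrt{l/k}$ and $\delta=\alpha-\alpha^{-1}=2/\sqrt{n^2-1}$. We must show $n\sum x_i^4\ge1+\delta^2$. Consider
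$$f(t)=t^4-2(1+\delta^2)t^2-4\delta t,\qquad f'(t)=4(t-\alpha)(t+\alpha^{-1})(t+\delta).$$
Since $f(t)<f(-t)$ for $t>0$, the unique global minimum of $f$ is at $\alpha$. Since $f(-1)<0=f(0)$, its unique minimum on $t\le0$ is at $-\alpha^{-1}$.

Replacing $x$ by $-x$ if necessary, at least $l$ coordinates are nonpositive. Hence
$$\sum f(\sqrt n\,x_i)\ge kf(\alpha)+lf(-\alpha^{-1}).$$
The linear and quadratic terms on the two sides agree. So $n^2\sum x_i^4\ge k\alpha^4+l\alpha^{-4}=n(1+\delta^2)$, with equality exactly as stated. ∎

### 4.2 The eigenvector equation

In any orthonormal basis, group the components of $W$ by their number of distinct indices. The same grouping is used in [LP2, §3]. Write $K_{ij}=W_{ijij}$ and $|K|^2=\sum_{i<j}K_{ij}^2$.

For a four-element index set, say $S=\{1,2,3,4\}$, put $u=(W_{1234},W_{1342},W_{1423})$ and $N_S=2|u|^2$. Then

$$1=|K|^2+2\sum_{p<q}\sum_aW_{apaq}^2+\sum_SN_S.\tag{4.1}$$

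Put $v_1=u_1^2+2u_2u_3$, and define $v_2,v_3$ cyclically. Since $\sum u_i=0$, we have $v_i=3u_i^2-|u|^2$ and $u_i^2\le\frac23|u|^2$. Thus

$$v_1+v_2+v_3=0,\qquad|v_i|\le\tfrac12N_S.\tag{4.2}$$

**Lemma 7.** *In every orthonormal basis, $K_{ij}^2\le\frac15$.*

*Proof.* By (2.1),
$$
\theta K_{12}=K_{12}^2+\sum_{q\ge3}\big(W_{121q}^2+W_{122q}^2-W_{1q2q}^2\big)+\sum_{p,q\ge3}W_{1p1q}W_{2p2q}+\sum_{3\le p<q}v_1(\{1,2,p,q\}).
$$
By (4.1), (4.2) and $2st\le s^2+t^2$, this is at most $K_{12}^2+\frac12(1-K_{12}^2)$. As $K_{12}\le1$, it follows that $K_{12}\le\theta-\sqrt{\theta^2-1}\le1/\sqrt5$. Lemma 4 gives $K_{12}\ge-\frac1{2\theta}>-1/\sqrt5$. ∎

Now let $h=\operatorname{diag}(x_1\ge\dots\ge x_n)$ be a unit eigenvector of $A$ with eigenvalue $\nu\ne0$. Then $\sum x_i=0$, and

$$\sum_jK_{ij}=0,\qquad\sum_jK_{ij}x_j=\nu x_i,\qquad\sum_ax_aW_{apaq}=0\quad(p\ne q).\tag{4.3}$$

Put $d_{ij}=(x_i-x_j)^2$. Insert (2.1) in $\theta\nu=\sum_{i,j}x_ix_jQ(W)_{ijij}$. The middle term of (2.1) contributes $|Ah|^2=\nu^2$. Grouping the other terms gives

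$$
\nu(\theta-\nu)=-\sum_{i<j}d_{ij}K_{ij}^2-2\sum_{p<q}\sum_a(x_a-x_p)(x_a-x_q)W_{apaq}^2+\sum_S\Phi_S.\tag{4.4}
$$

Here, for $S=\{i<j<k<l\}$, we have $\Phi_S=2(s_1v_1+s_2v_2+s_3v_3)$ with
$$s_1=x_ix_j+x_kx_l\ \ge\ s_2=x_ix_k+x_jx_l\ \ge\ s_3=x_ix_l+x_jx_k.$$

Define
$$w=\tfrac14(x_1+x_2-x_{n-1}-x_n)^2\in(0,1].$$
Subtracting $s_2$ from each $s_i$ and using (4.2), we obtain

$$|\Phi_S|\le(s_1-s_3)N_S=(x_i-x_k)(x_j-x_l)N_S\le wN_S.\tag{4.5}$$

**Proposition 8.** *Every eigenvalue of $A$ is at least $-0.615$.*

*Proof.* Let $\nu=-\beta<0$. Fix $p<q$, and put $y_a=W_{apaq}$ and $m=\big(\frac12(1-x_p^2-x_q^2)\big)^{1/2}$. Since $\sum x_ay_a=0$ and $y_p=y_q=0$,
$$\sum x_a^2y_a^2\le\tfrac12\Big(\sum|x_ay_a|\Big)^2\le m^2|y|^2.$$
The Cauchy–Schwarz and triangle inequalities now give
$$\sum_a(x_a-x_p)(x_a-x_q)y_a^2\le(m+|x_p|)(m+|x_q|)|y|^2\le(2m^2+x_p^2+x_q^2)|y|^2=|y|^2.$$
Combine this with (4.1), (4.4) and (4.5), and then apply (3.2) and Lemma 7:
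$$\beta(\theta+\beta)\le1+\sum_{i<j}(d_{ij}-1)_+K_{ij}^2\le\tfrac65.$$
Since $\theta>1.3432$, this forces $\beta<0.615$. ∎

**Proposition 9.** *If $A$ has an eigenvalue $\nu\ge0.79$, then $W\in O(n)\cdot W_{\rm sym}$.*

*Proof.* We have $-(x_a-x_p)(x_a-x_q)\le\frac14(x_1-x_n)^2\le w$. So (4.1), (4.4) and (4.5) give

$$\theta\nu\le\nu^2+w-\sum_{i<j}(w+d_{ij})K_{ij}^2.\tag{4.6}$$

By (4.3) and Lemma 6,

$$\nu=2\sum_{i<j}x_ix_jK_{ij}=2\sum_{i<j}G_{ij}K_{ij}\le\nu_*|K|\le\nu_*.\tag{4.7}$$

*Case 1: $w\le\frac35$.* We have $\sum_{i<j}d_{ij}K_{ij}=-\nu$ and $\sum_{i<j}d_{ij}=n$. Hence $\sum_{i<j}d_{ij}K_{ij}^2\ge\nu^2/n$. With $|K|\ge\nu/\nu_*$, inequality (4.6) becomes

$$
\theta\le\frac{n-1}n\nu+w\Big(\frac1\nu-\frac\nu{\nu_*^2}\Big)
=\theta_n-(\nu_*-\nu)\Big[\frac{n-1}n-w\Big(\frac1{\nu\nu_*}+\frac1{\nu_*^2}\Big)\Big].
$$

The bracket is at least $\frac{29}{30}-\frac35\cdot1.51>0$. Since $\theta\ge\theta_n$, we get $\nu=\nu_*$, so equality holds throughout (4.7).

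Thus $|K|=1$, which means that $W$ is diagonal. Moreover $K=G/|G|$, and $x$ is extremal in Lemma 6. So $K$ is constant on each of the three blocks determined by $\mathbb R^k\oplus\mathbb R^l$. The zero row sums determine such a matrix up to scale. Since $P(W)>0$, we conclude that $W\in O(n)\cdot W_{\rm sym}$.

*Case 2: $w>\frac35$.* We show that this case cannot occur. Put
$$\Gamma=\sum x_i^4+2\sum_{i<j}\frac{x_i^2x_j^2d_{ij}}{w+d_{ij}},\qquad\text{so that}\qquad2w\sum_{i<j}\frac{x_i^2x_j^2}{w+d_{ij}}=1-\Gamma.$$

We claim that $\Gamma\ge w^2/2$. With $t=-x_ix_j$,
$$\frac{t^2d_{ij}}{w+d_{ij}}\ge\frac5{16}wt-\frac3{64}w^2 .$$
For $t\le0$ this is trivial. For $t>0$, use $d_{ij}\ge4t$ and the tangent line at $t=w/4$ to the convex function $4t^3/(w+4t)$.

Put $p=\frac12(x_1+x_2)$ and $q=-\frac12(x_{n-1}+x_n)$, so that $w=(p+q)^2$. Keeping only the four pairs with $i\le2$ and $j\ge n-1$, we get
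$$\Gamma\ge2p^4+2q^4+\tfrac52wpq-\tfrac38w^2=\tfrac12w^2+\tfrac18(w-4pq)(9w-8pq)\ge\tfrac12w^2 .$$
This proves the claim.

Cauchy–Schwarz, applied to the first equality in (4.7), now gives $\sum_{i<j}(w+d_{ij})K_{ij}^2\ge w\nu^2/(2-w^2)$. By (4.6),
$$\theta\le g(\nu):=\frac w\nu+\nu\Big(1-\frac w{2-w^2}\Big).$$
The function $g$ is convex, and $\nu\in[0.79,\sqrt2]$. At the right endpoint,
$$g(\sqrt2)=\sqrt2\Big(1-\frac{w^3}{2(2-w^2)}\Big)<1.33 .$$

For the left endpoint, we use $w/(2-w^2)\ge1.6w-0.696$ on $[0,1]$. This follows from convexity: use the tangent line at $5/6$ when $w\le0.84$, and the tangent line at $0.84$ otherwise. Hence
$$0.79\,g(0.79)\le w+0.6241(1.696-1.6w)<1.06,$$
so $g(0.79)<1.342$. Both endpoint values are below $\theta$, a contradiction. ∎

## 5. The fourth-moment inequality

**Proposition 10.** $\mathfrak m\ge\sqrt{30}\,\theta-5-\frac12\theta^2$.

*Proof.* Let $\mathcal T\subset V^{\otimes3}$ consist of the tensors that are skew in the last two slots and have zero cyclic sum. This is the Schur module $\mathbb S_{21}V$. Define $T^x\in\mathcal T$ by $T^x_{abc}=\frac12W_{xabc}$, and put
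$$\rho_{xy}=\langle T^x,T^y\rangle,\qquad Z=\sum_xT^x\otimes T^x\in E:=S^2\mathcal T\subset V^{\otimes6},\qquad r=|\rho|^2=|Z|^2.$$
Then $\rho\ge0$ and $\operatorname{tr}\rho=1$, so $\operatorname{tr}\rho^3\ge r^2$.

**Step 1: a formula for $\theta^2-\mathfrak m$.** Write $\{B,C\}=\sum B_{ik,jl}C_{il,jk}$ for 4-tensors. Taking norms in (2.3) gives

$$
\begin{aligned}
\theta^2-\mathfrak m&=-\tfrac12\{D,D\}+2\{D^-,D^-\}-2\{D^-,D^+\}\\
&=6\{D^-,D^-\}-\tfrac12\{D^++3D^-,D^++3D^-\}.
\end{aligned}
$$

On $V^{\otimes6}$, let $\tau$ be the transposition of slots 1 and 4. Let $J$ be the sum of the nine transpositions $(i,3+j)$ with $1\le i,j\le3$. By (2.2),
$$\langle(i,3+j)Z,Z\rangle=\{B^i,B^j\},\qquad\text{where }B^1=D^-,\quad B^2=B^3=\tfrac14D .$$
Since $B^1+B^2+B^3=\frac12(D^++3D^-)$, we obtain

$$\theta^2-\mathfrak m=\langle(6\tau-2J)Z,Z\rangle.\tag{5.1}$$

**Step 2: a linear constraint on $Z$.** Let $\mathcal R=\mathbb S_{22}V$ be the space of curvature tensors. Give $\mathcal F=S^2V\otimes\mathcal R$ the norm with $|C\otimes U|=|C|\,\|U\|$. View $E$ as the space of quadratic forms on $\mathcal T$, and define linear maps $\phi,\chi:\mathcal F\to E$ by

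$$
\begin{aligned}
\phi(C\otimes U)(T,T)&=\langle C_1\hat U_{23}T,T\rangle,\\
\chi(C\otimes U)(T,T)&=\langle(C_1\hat U_{23}+C_2\hat U_{13}+C_3\hat U_{12})T,T\rangle .
\end{aligned}
$$

Subscripts indicate the slots on which an operator acts.

Formula (2.1) says that $Q(W)=(\hat W_{12}+\hat W_{13}+\hat W_{23})W$. The tensor $W$ is invariant under the Klein four-group of slot permutations, so in each term of $\langle Z,\chi(C\otimes W)\rangle$ we may move $C$ to the fourth slot. This gives
$$\langle Z,\chi(C\otimes W)\rangle=\tfrac14\langle C_4Q(W),W\rangle_{V^{\otimes4}}=\theta\langle C,\rho\rangle.$$
Taking $Y=\rho\otimes W$, we get

$$\langle\chi^*Z,Y\rangle=\theta r.\tag{5.2}$$

**Step 3: diagonalization.** We use three standard facts; see [FH].

- As a $GL(V)$-module, $E=\mathbb S_{42}\oplus\mathbb S_{321}\oplus\mathbb S_{222}\oplus\mathbb S_{3111}$.
- By Pieri's rule, $\mathcal F=\mathbb S_{42}\oplus\mathbb S_{321}\oplus\mathbb S_{222}$.
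- On tensors of type $\lambda$, the sum of all transpositions acts by the sum of the contents of the boxes of $\lambda$. This sum is zero for $(2,1)$ and $(2,2)$.

Both decompositions are orthogonal. All our maps, their adjoints, and the projections onto $E$ and $\mathcal F$ are linear combinations of slot permutations. So they are $GL(V)$-equivariant and compatible with passing to a subspace of $V$.

By Schur's lemma, the quantities in the following table are the same for all unit $Z'\in E$ of a given type, and different types do not interact.

| type of $Z'$ | $42$ | $321$ | $222$ | $3111$ |
|---|---|---|---|---|
| $\langle JZ',Z'\rangle$ | $5$ | $0$ | $-3$ | $-3$ |
| $\langle\tau Z',Z'\rangle$ | $1$ | $-2/3$ | $-1/3$ | $1/3$ |
| $\lvert\chi^*Z'\rvert^2$ | $1$ | $6$ | $3$ | $0$ |

The first row lists the content sums. We now verify the other two.

*The first three columns.* These types occur for $V=\mathbb R^3$. There $T_{abc}=\sum_pN_{ap}\varepsilon_{pbc}/\sqrt2$ identifies $\mathcal T$ isometrically with the traceless matrices $N$. Then $E$ consists of the operators on $\mathbb R^3\otimes\mathbb R^3$ that commute with the flip $F$ and have zero partial traces, and $\tau$ is multiplication by $F$. The summands have dimensions $27$, $8$ and $1$, with representatives

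$$Z_{42}=N_0\otimes N_0,\qquad Z_{321}=(F-\tfrac23)(N_1\otimes1+1\otimes N_1),\qquad Z_{222}=F-\tfrac13 .$$

Here $N_0$ is traceless of rank one with $(N_0)_{33}=1$, and $N_1=\operatorname{diag}(-1,-1,2)$.

The operator $Z_{42}$ vanishes on $\Lambda^2$. The squared norms of the restrictions to $(S^2,\Lambda^2)$ are $(\frac{10}3,\frac{50}3)$ for $Z_{321}$ and $(\frac83,\frac{16}3)$ for $Z_{222}$. This gives the second row.

In this model $\phi^*Z'=\frac12(1+F)Z'$. So $\phi^*$ multiplies squared norms by $1,\frac16,\frac13$ on the three types. On each type $\chi^*$ is a multiple of $\phi^*$.

To find the multiples, take $C=e_3\otimes e_3$, and let $U$ be the projection onto $e_1\wedge e_2$. Then
$$\phi(C\otimes U)(T,T)=N_{33}^2,\qquad\chi(C\otimes U)(T,T)=N_{33}^2+2(N_{11}N_{22}-N_{12}N_{21}).$$
So the multiple is $1+2b/a$, where $a$ and $b$ are the diagonal entries of $Z'$ at the unit vectors along $e_3\otimes e_3$ and $e_1\wedge e_2$. For our representatives, $(a,b)$ equals $(1,0)$, $(\frac43,\frac{10}3)$ and $(\frac23,-\frac43)$. The multiples are $1$, $6$ and $-3$, which gives the third row.

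*The last column.* Here $\chi^*=0$, because this type does not occur in $\mathcal F$. Write $e_{ij}=e_i\otimes e_j-e_j\otimes e_i$, and define elements of $\mathcal T$ by
$$T_j=e_1\otimes e_{1j},\qquad T'_{kl}=2e_1\otimes e_{kl}+e_k\otimes e_{1l}-e_l\otimes e_{1k}.$$
Let $Z'=\sum(T_j\otimes T'_{kl}+T'_{kl}\otimes T_j)$, summed over the cyclic permutations $(j,k,l)$ of $(2,3,4)$.

This tensor has weight $(3,1,1,1)$ and is alternating in $e_2,e_3,e_4$. By Pieri's rule, its only possible types are $411$ and $3111$, and only the latter occurs in $E$. The terms with $e_1$ in slots 1 and 4 carry $\frac23$ of $|Z'|^2$ and are fixed by $\tau$. The sum of the other terms changes sign under $\tau$. So the entry is $\frac13$, and the table is verified.

**Step 4: Cauchy–Schwarz.** Let $p_\lambda$ and $q_\lambda$ be the squared norms of the components of $Z$ and $Y$. By (5.1) and the table,

$$8r-(\theta^2-\mathfrak m)=12p_{42}+12p_{321}+4p_{222}.\tag{5.3}$$

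We have $\sum q_\lambda=r$. Now pair $Y=\rho\otimes W$ with its image under the sum of all transpositions. The transposition within $\rho$ contributes $r$, and those within $W$ contribute $0$ in total. Each of the other eight contributes $\operatorname{tr}\rho^3$. Thus $5q_{42}-3q_{222}=r+8\operatorname{tr}\rho^3$, and

$$q_{42}+6q_{321}+9q_{222}=5r-8\operatorname{tr}\rho^3\le r(5-8r).\tag{5.4}$$

By (5.2) and the table,
$$\theta r\le\sqrt{p_{42}q_{42}}+\sqrt{6p_{321}q_{321}}+\sqrt{3p_{222}q_{222}} .$$
Cauchy–Schwarz with (5.3) and (5.4) gives
$$12\theta^2r^2\le(8r-\theta^2+\mathfrak m)\,r(5-8r).$$
In particular $z=5-8r$ is positive, and
$$\theta^2-\mathfrak m\le5+\tfrac32\theta^2-z-\frac{15\theta^2}{2z}\le5+\tfrac32\theta^2-\sqrt{30}\,\theta .\qquad∎$$

## 6. Proof of Theorem 1

Suppose that $W\notin O(n)\cdot W_{\rm sym}$. By Propositions 8 and 9, all $\nu_a$ lie in $[-0.615,0.79]$. Summing $\nu_a^2(\nu_a+0.615)(\nu_a-0.79)\le0$ gives
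$$\sum\nu_a^4\le0.175\sum\nu_a^3+1.45755 .$$
Together with Proposition 5 and (2.4), this yields $\mathfrak m\le0.175\,\theta+1.219$. Proposition 10 therefore implies

$$(\sqrt{30}-0.175)\,\theta-5-\tfrac12\theta^2\le1.219.\tag{6.1}$$

By (2.4), $\theta\le\frac32(0.79+0.745)<3$, so $\theta\in[1.3432,3]$. The left side of (6.1) is concave in $\theta$. It exceeds $1.2198$ at $\theta=1.3432$ and exceeds $6$ at $\theta=3$. This contradicts (6.1). ∎

## 7. Geometric consequences

**Proof of Theorem 2.** Normalize the volume measure to have total mass one, and put $f=\|W\|$. We use the Sobolev inequality of Ilias [I]: if $\mathrm{Ric}\ge\lambda g$ with $\lambda>0$, then
$$\|f\|_{2n/(n-2)}^2\le\frac{4(n-1)}{n(n-2)\lambda}\|\nabla f\|_2^2+\|f\|_2^2 .$$

On an Einstein manifold, $\Delta W=2\lambda W-2Q(W)$. We follow the usual integral argument (compare [HV, C]). Integrate against $W$, and apply Theorem 1, Hölder's inequality, the hypothesis and the Sobolev inequality:

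$$
\begin{aligned}
\int\|\nabla W\|^2+2\lambda\int f^2=2\int P(W)&\le2\theta_n\|f\|_{n/2}\,\|f\|_{2n/(n-2)}^2\\
&\le\frac{8(n-1)}{n(n-2)}\int|\nabla f|^2+2\lambda\int f^2 .
\end{aligned}
$$

Since $|\nabla f|\le\|\nabla W\|$ and $8(n-1)<n(n-2)$, we get $\nabla W=0$. So $M$ is locally symmetric, $f$ is constant, and
$$\lambda f^2=P(W)\le\theta_nf^3\le\lambda f^2.$$

Either $W=0$, or $f=\lambda/\theta_n$ and equality holds in Theorem 1. In the second case the curvature tensor is that of the Einstein product. A locally symmetric space is determined locally by its curvature tensor at one point, so the theorem follows. ∎

**Proof of Theorem 3.** Let $\mathrm{Ric}_0$ be the traceless Ricci tensor. By [BW, §2], the ODE $R'=Q(R)$ gives
$$\mathrm{scal}'=\frac{\mathrm{scal}^2}n+|\mathrm{Ric}_0|^2,\qquad W'=Q(W)+\frac1{n-2}(\mathrm{Ric}_0\wedge\mathrm{Ric}_0)_{\rm Weyl}.$$
The function $u=\mathrm{scal}-c\|W\|$ is locally Lipschitz. Theorem 1 and Lemma 6 give, almost everywhere,

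$$u'\ge\frac{\mathrm{scal}^2}n-c\,\theta_n\|W\|^2+\Big(1-\frac{c\,n\theta_n}{2(n-1)(n-2)}\Big)|\mathrm{Ric}_0|^2.\tag{7.1}$$

For $c$ in the stated range, $u'\ge\frac1n(\mathrm{scal}+c\|W\|)\,u$. So $u\ge0$ is preserved. The cone is closed, convex and $O(n)$-invariant, and Hamilton's maximum principle [Ha] gives the statement about the Ricci flow.

Conversely, (7.1) is an equality for the right derivative of $u$ at two boundary points of the cone:

- $W=W_{\rm sym}$, $\mathrm{scal}=c$ and $\mathrm{Ric}_0=0$. Invariance here forces $c\ge n\theta_n$.
- $W=0$, $\mathrm{scal}=0$ and $\mathrm{Ric}_0$ extremal in Lemma 6. Invariance here forces the upper bound on $c$. ∎
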